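# A Denjoy theorem for generalized interval exchanges with arbitrary rotation number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irrational generalized interval exchange transformation whose derivative has a logarithm of bounded variation is topologically conjugate to a piecewise affine one. The result holds in every genus and under no arithmetic condition. It extends Denjoy's theorem to higher genus, where conjugacy to an isometry is known to fail. The proof rests on a shadowing theorem for Birkhoff sums which does not use hyperbolicity of the Rauzy–Veech cocycle: over any interval exchange with no connections, the special Birkhoff sums of a function of bounded variation stay uniformly close to those of a step function.

## 1. Introduction and main results

### 1.1. Denjoy's theorem and its failure in higher genus

Denjoy [De] proved that a circle diffeomorphism with irrational rotation number, whose derivative has bounded variation, is topologically conjugate to a rotation. The same holds for homeomorphisms of *class P*, namely absolutely continuous maps $T$ such that $\log DT$ has bounded variation [He]. The theorem requires nothing of the rotation number beyond irrationality.

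In higher genus, circle maps are replaced by *generalized interval exchange transformations* (GIETs), the Poincaré maps of flows on surfaces. An irrational GIET is still semi-conjugate to a standard interval exchange transformation (IET), but it can have wandering intervals, even when its branches are affine. The first example is due to Levitt [Le]. Uniquely ergodic ones were found by Camelier and Gutierrez [CG] and studied further by Cobo [Co] and by Bressaud, Hubert and Maass [BHM]. Marmi, Moussa and Yoccoz [MMY2] showed that they exist for almost every rotation number in every genus $g\ge2$.

Isometries are therefore too few to serve as topological models. This leaves the following question.

> *Is every irrational GIET of class P topologically conjugate to a piecewise affine map, or does non-linearity create new topological types?*

The closest earlier result is due to Ghazouani and Ulcigrai [GU]. Under a full measure Diophantine condition, they prove that a divergent renormalization orbit of a smooth GIET is shadowed, up to lower order terms, by that of an affine IET. They deduce that the GIET has wandering intervals when its shadow has exponentially distorted towers. This gives the existence of wandering intervals, but does not identify the conjugacy class. In the opposite direction, Ferenczi, Hubert and Zamboni [FHZ] give codings of merely continuous GIETs which come from no affine IET. We know of no earlier answer to the question, even for almost every rotation number.

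### 1.2. Affine models

We answer it for all irrational rotation numbers. Definitions are recalled in §2.1.

**Theorem A** (Denjoy's theorem in any genus). *Every irrational GIET $T$ of class P is topologically conjugate to a GIET whose branches are piecewise affine. The number of affine pieces is bounded in terms of the number of branches of $T$ and the variation of $\log DT$.*

**Corollary.** *A standard IET with no connections is the semi-conjugate image of an irrational GIET of class P with a wandering interval if and only if it is the semi-conjugate image of a piecewise affine one with a wandering interval.*

The regularity assumption cannot be weakened to $\mathcal C^1$, since Denjoy's $\mathcal C^1$ counterexamples are not conjugate to piecewise affine circle homeomorphisms. The model in Theorem A may have break points inside its branches, and we do not claim that they can be avoided. Maps with connections or flips are not treated here.

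### 1.3. Shadowing without a Diophantine condition

For a standard IET $T_0$ and $k\ge 0$, write
$$S_k\varphi=\sum_{0\le i<k}\varphi\circ T_0^i,\qquad S_{-k}\varphi=-\sum_{1\le i\le k}\varphi\circ T_0^{-i}.$$
The *special Birkhoff sum* $\varphi^{(n)}$ is the sum of $\varphi$ up to the first return to the $n$-th inducing interval of Rauzy–Veech induction.

**Theorem B** (Shadowing by step functions). *Let $T_0$ be a standard IET on $d$ intervals with no connections. Let $\varphi$ be right-continuous with variation at most $V$, and let $0<\varepsilon<1$. There is a step function $\psi$, whose number of steps is bounded in terms of $d,V,\varepsilon$, with the following properties.*

1. *At every Zorich time $n$ we have $|\psi^{(n)}-\varphi^{(n)}|\le\varepsilon$ outside a countable set.*
2. *Let $u$ be the left endpoint of an interval of $T_0$, and fix a sign. If $\sum_{k\ge0}\exp S_{\pm k}\varphi(u)<\infty$, then*
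$$\sup_{k\ge0}\big(S_{\pm k}\psi(u)-(1-\varepsilon)S_{\pm k}\varphi(u)\big)<\infty .$$

The idea of comparing the special Birkhoff sums of $\log DT$ with those of a piecewise constant function is the one used in [GU]. There the function is constant on the exchanged intervals, and is found using Oseledets hyperbolicity. Here finitely many further discontinuities are allowed. In return, the error is uniformly small and the rotation number is arbitrary.

### 1.4. Strategy of the proof

A wandering interval corresponds to an orbit along which $\sum_k\exp S_k\varphi$ converges, where $\varphi$ is induced by $\log DT$. Conversely, as in [CG, Co, MMY2], such an orbit for a step function can be blown up to produce an affine map. Thus Theorem A follows from part (2) of Theorem B.

To construct $\psi$, we use its discontinuities as controls. Each step of the induction cuts a tower in two, and we may decide on which side of the cut each discontinuity of that tower lies. Finitely many points therefore provide a control at every step. There are three difficulties.

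* A tower may keep absorbing other towers for an arbitrarily long time, and the points sent to it are unavailable meanwhile. We show that a bounded number of points per waiting period is enough. The proof is an induction on $d$ which deletes a letter that never wins, a reduction of the kind used in [MMY1].
* The error must be small compared with the variation of $\varphi$. We achieve this by first discretizing the variation, using integral network flows.
* Inside the towers, errors accumulate from level to level, while wandering intervals may shrink very slowly. We add finitely many marked points which follow the heaviest part of each tower, in the spirit of the heavy path decomposition of Sleator and Tarjan [ST]. The error at a point is then at most a small multiple of the logarithm of its weight.

### 1.5. Organization of the paper

Section 2 contains background and the linear recursion satisfied by special Birkhoff sums. Sections 3 and 4 deal with the first two difficulties; they concern finite Rauzy–Veech paths and are independent of each other. Theorem B is proved in Section 5 and Theorem A in Section 6.

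## 2. Background material

### 2.1. Generalized interval exchange transformations

A *GIET* on $d$ intervals is a bijection $T$ of $[0,1)$, together with a partition into half-open intervals $I_\gamma$, such that $T$ is an increasing homeomorphism from each $I_\gamma$ onto a half-open interval. The indices $\gamma$ are called *letters*. We write $u_\gamma$ for the left endpoint of $I_\gamma$ and call these points the *endpoints*. The map is a *standard IET* if its branches are translations. It is of *class P* if its branches are absolutely continuous and $\log DT$ agrees almost everywhere with a function of bounded variation.

The orders of the intervals $I_\gamma$ and $T(I_\gamma)$ give the *top* and *bottom rows* of letters, which we assume irreducible. A *connection* is a relation $T^k(Tu_\beta)=u_\alpha$ with $k\geq 0$, $Tu_\beta\ne0$ and $u_\alpha\neq0$. A standard IET with no connections is minimal [Ke].

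A GIET is *irrational* if it has no connections and every letter wins infinitely often in Rauzy–Veech induction. We use the following result [Yo]. If $T$ is irrational, there are a standard IET $T_0$ with no connections and a continuous non-decreasing surjection $h:[0,1]\to[0,1]$, sending endpoints to endpoints, such that $h\circ T=T_0\circ h$ branch by branch.

### 2.2. Rauzy–Veech induction and towers

Let $T_0$ be a standard IET; see [Yo] for the facts in this paragraph. In a *step* of the induction, the last letters of the two rows are compared. The one with the longer interval *wins*. The step has *top* or *bottom type* according to the row which the winner ends. In the other row, the loser is moved to just after the winner.

At *time* $n$, that is, after $n$ steps, $[0,1)$ is partitioned into the *floors* of $d$ towers, one for each letter, based on an interval $I^{(n)}=[0,e_n)$. Step $n$ cuts the tower of the winner vertically. Its left part stays. Its right part $P_n$, called the *piece*, is placed above the tower of the loser for top type, and below it for bottom type.

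The left side of the tower of $\gamma$ is always an orbit segment
$$\{T_0^ku_\gamma:\ -b_\gamma(n)\le k<a_\gamma(n)\},$$
where $-b_\gamma(n)\le0<a_\gamma(n)$ are the first backward and forward entry times of $u_\gamma$ in $I^{(n)}$. If there are no connections, then $e_n\to0$. In that case $a_\gamma(n)\to\infty$ unless $T_0u_\gamma=0$, and $b_\gamma(n)\to\infty$ unless $u_\gamma=0$.

Since floors are disjoint, if $x,x'$ are in the base of a tower of height $q$, then
$$|S_k\varphi(x)-S_k\varphi(x')|\le \operatorname{Var}\varphi\qquad(0\le k\le q).\tag{2.1}$$

A *run* is a maximal sequence of consecutive steps of the same type. It has a single winner, who is the first loser of the next run. The *Zorich times* are $0$ and the ends of the runs.

A *finite path* is a pair of rows, possibly reducible, with a sequence of $N$ steps, the last letters being distinct before each step. It is realized by a standard IET, and the combinatorics of the floors depends only on the path. The floors at time $N$ are called *final*. In any floor of the tower of $\gamma$, the leftmost final floor belongs to the final tower of $\gamma$.

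Every tower at a time $n\le N$ is a grid, with one *column* above each final floor of its base. A *rectangle* is the intersection of a range of consecutive floors with a range of consecutive columns, in one tower at one time. A *slab* is a rectangle of full width. The pieces which a letter receives in steps of one type, during a period in which it does not win, form a slab.

### 2.3. Marked points

Suppose that $T_0$ has no connections. Let $Y$ be a finite set of points on distinct orbits, none of which contains an endpoint. Declaring these points to be endpoints gives an IET $T_0'$ with no connections, which we call a *refinement* of $T_0$.

**Lemma 2.1.** *Each $I^{(n)}$ is the inducing interval of $T_0'$ at some time $\tau(n)$. The interior of a run of $T_0'$ contains at most one time $\tau(n)$ with $n$ a Zorich time of $T_0$.*

*Proof.* The point $e_{n+1}$ is the largest of the entry points $T_0^{a_\gamma(n)}u_\gamma$ and $T_0^{-b_\gamma(n)}u_\gamma$. Step $n+1$ has top type exactly when this point is a forward entry. The same rule applies to $T_0'$.

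As long as $e_{n+1}<e'\le e_n$, these points remain first entries in $[0,e')$. So the induction of $T_0'$ cannot skip $e_{n+1}$, and reaches it by a step of the same type as step $n+1$ of $T_0$. At a positive Zorich time $n$, steps $n$ and $n+1$ have different types. Hence $\tau(n+1)$ lies beyond the end of the run containing step $\tau(n)$. ∎

### 2.4. Charges and the linear recursion

Fix a finite path. A *charge* is a real function $w$ on the set of final floors, extended additively to their unions.

Given *initial data* $(l_\gamma(0),r_\gamma(0))_\gamma$ and real *controls* $v_1,\dots,v_N$, we define a *solution* as follows. At step $n$, with winner $\beta$ and loser $\alpha$, put
$$c_n=r_\beta-v_n,\qquad (l_\alpha,\ r_\alpha,\ r_\beta)\longleftarrow(l_\alpha+c_n,\ r_\alpha+r_\beta,\ c_n),\tag{2.2}$$
and leave the other entries unchanged. We call $c_n$ the *cut value*.

The basic example is the following. A charge $w$ and values $\theta(u_\gamma)$ determine a step function $\theta$. On a final floor $x\subset I_\gamma$, it equals $\theta(u_\gamma)$ plus the charge of the part of $I_\gamma$ to the left of $x$. Let $l_\gamma$ be the sum of $\theta$ along the left side of the tower of $\gamma$, and let $r_\gamma-l_\gamma$ be the charge of this tower. This is a solution with controls $w(P_n)$, and $c_n$ is the sum of $\theta$ along the left side of $P_n$. We call it the *solution of $\theta$*.

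For any solution, let $f_\gamma(n)$ and $g_\gamma(n)$ be the sums of the cut values over the steps up to time $n$ which $\gamma$ loses, of top and bottom type respectively. Thus $l_\gamma=l_\gamma(0)+f_\gamma+g_\gamma$. For the solution of $\theta$,
$$S_{a_\gamma(n)}\theta(u_\gamma)=\theta(u_\gamma)+f_\gamma(n),\qquad S_{-b_\gamma(n)}\theta(u_\gamma)=-g_\gamma(n).\tag{2.3}$$

Set $e(0)=0$. If step $n$ has loser $\alpha$, set $e(n)=f_\alpha(n-1)$ for top type and $e(n)=-g_\alpha(n-1)$ for bottom type. Define:

* $F_\gamma=f_{\gamma'}$ if $\gamma'$ follows $\gamma$ in the bottom row, and $F_\gamma=e$ if $\gamma$ is last in that row;
* $G_\gamma=g_{\gamma''}$ if $\gamma''$ follows $\gamma$ in the top row, and $G_\gamma=-e$ if $\gamma$ is last in that row.

**Lemma 2.2.** *Let $K=\sum_\gamma|r_\gamma(0)|$.*

1. *At all times, $\sum_\gamma|r_\gamma-F_\gamma-G_\gamma|\le K$.*
2. *If $\alpha$ never wins, then $|F_\alpha(n)-f_\alpha(n)|\le K+|\sum v_j|$, where the sum is over the steps $j\le n$ of top type lost by $\alpha$. The same holds for $G_\alpha-g_\alpha$ and bottom type.*

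*Proof.* Put $\kappa_\gamma=r_\gamma-F_\gamma-G_\gamma$. Consider a step $n$ of top type with winner $\beta$ and loser $\alpha$, and denote new values by a prime. Before the step, $F_\alpha=e$ and $G_\beta=-e$. After it,
$$F'_\alpha=F_\beta,\qquad G'_\alpha=G_\alpha,\qquad F'_\beta=f_\alpha+c_n,\qquad G'_\beta=-f_\alpha,$$
and all other $F_\gamma,G_\gamma$ are unchanged. Hence $\kappa'_\beta=0$ and $\kappa'_\alpha=\kappa_\alpha+\kappa_\beta$. Steps of bottom type are symmetric. This proves (1).

In the same step, $F_\alpha-f_\alpha$ increases by $F_\beta-e-c_n=v_n-\kappa_\beta$, and $G_\alpha-g_\alpha$ is unchanged. If $\alpha$ never wins, then $\sum_{\gamma\ne\alpha}|\kappa_\gamma|$ is non-increasing, and drops by $|\kappa_\beta|$ whenever $\alpha$ loses. This proves (2). ∎

## 3. Control of special Birkhoff sums

### 3.1. Statement

The *load* of a sequence $(z_n)$ is the maximum of $\sum|z_n|$ over the steps lost by one letter during a period in which that letter does not win.

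We consider finite paths whose runs are divided into consecutive *stages*. The endpoints of the stages are the *boundary times*.

**Proposition 3.1** (Control with bounded load). *For all $d,s,D$ there is a constant $C$ with the following property. Take a finite path on $d$ letters with at most $s$ stages in each run. Take a charge $w$ with $|w(R)|\le D$ for every slab $R$, and initial data bounded by $D$. Then there are integers $z_n$ such that the solution with controls $v_n=z_n+w(P_n)$ satisfies:*

* *(a) the load of $(z_n)$ is at most $C$;*
* *(b) $|c_n|\le C$ for all $n$;*
* *(c) $f_\gamma\le C$ and $-g_\gamma\le C$ at all times;*
* *(d) $|f_\gamma|,|g_\gamma|\le C$ at boundary times.*

In this section, *bounded* means bounded in terms of $d,s,D$. By (b) and (d), $e$ is bounded at boundary times. By Lemma 2.2(1), so are $l$ and $r$.

This allows us to concatenate. The steps between times $n_0$ and $n_1$ form a finite path for the map induced on $I^{(n_0)}$. Give each of its final floors the charge of the part of the time-$n_0$ tower lying over it. Its slabs then correspond to slabs of the original path, and the pieces keep their charges. Therefore, *if the proposition holds for each of a bounded number of consecutive subpaths, it holds for their union.*

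### 3.2. A single run

By concatenation it suffices to treat one stage. Suppose that it has top type, winner $\beta$ and $N$ steps. The losers $\alpha_1,\dots,\alpha_p$ follow each other cyclically.

The numbers $t_n=r_\beta(0)-\sum_{j\le n}w(P_j)$ satisfy $|t_n|\le dD$. Fix the least integer $B\ge dD$. For $0\le n_0\le N$, choose the $z_n$ so that
$$z_1+\dots+z_n=\begin{cases}B&(1\le n\le n_0),\\-B&(n>n_0).\end{cases}$$
The load is at most $3B$. The cut value $c_n=t_n-(z_1+\dots+z_n)$ lies in $[-2B,0]$ for $n\le n_0$, and in $[0,2B]$ afterwards.

The total $c_1+\dots+c_N$ is non-negative for $n_0=0$ and non-positive for $n_0=N$. It drops by $2B$ when $n_0$ increases by one. Choose $n_0$ so that it lies in $[-2B,0]$. Then all partial sums $c_1+\dots+c_n$ are non-positive.

Finally, $c_{n+1}-c_n=-v_{n+1}$. Summing over the steps $n$ lost by $\alpha_i$ shows that $f_{\alpha_{i+1}}-f_{\alpha_i}$ is bounded at all times. So each $f_{\alpha_i}(n)$ is at bounded distance from $(c_1+\dots+c_n)/p$, and (a)–(d) follow. For bottom type, exchange $B$ and $-B$.

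### 3.3. A letter which never wins

We argue by induction on $d$; for $d=1$ there are no steps. Assume the proposition for $d-1$ letters, and consider a path on $d$ letters in which $\alpha$ never wins.

*Step 1: reduction.* Whenever $\alpha$ ends a row, it loses the next step. Consecutive losses of $\alpha$ have the same type. If $\alpha$ loses and again ends a row, it keeps losing until the end of the path.

By §3.2 and concatenation, we may remove such a final stretch, together with one more step. So we may assume that $\alpha$ ends neither row at the final time. Then $\alpha$ never loses twice in a row. Moreover, any loss of $\alpha$ other than the first step is preceded by a step with the same winner.

*Step 2: the collapsed path.* Delete $\alpha$ from the rows, and delete the steps which it loses. This gives a finite path on $d-1$ letters. Its final floors are those of the original path, in the same order, except for the floors of the final tower of $\alpha$, which we call $\alpha$-floors.

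After a step of top type the winner still ends the top row, so $\alpha$ cannot lose a step of bottom type next. The symmetric statement holds as well. Hence every collapsed run lies in one original run, and inherits at most $s$ stages.

Define a charge $\tilde w$ by transferring the charge of each $\alpha$-floor in $I_\gamma$, $\gamma\neq\alpha$, to the nearest floor on its left which is not an $\alpha$-floor. This floor lies in $I_\gamma$. The charge of $I_\alpha$ is discarded.

*Step 3: the charge $\tilde w$ is bounded on slabs.* First, at most one $\alpha$-floor has an $\alpha$-floor as its right neighbour. To see this, let $\theta$ be the indicator function of the $\alpha$-floors. Give each final floor the jump of $\theta$ at its right endpoint as charge, with $\theta(1)=0$. For the solution of $\theta$ we have $K\le1$, and $f_\gamma=g_\gamma=0$ for $\gamma\ne\alpha$. At the final time $F_\alpha=G_\alpha=0$, so $r_\alpha\le1$ by Lemma 2.2(1). But $r_\alpha$ counts the floors in question.

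Now take a slab $R$ in the tower of $\gamma\ne\alpha$ at some time. Consider the right neighbours of its floors, at that time, which lie in the same initial interval. Successive neighbours are successive floors of one tower, except when a floor of $R$ ends an initial interval or its neighbour is a top floor. Each exception occurs at most $d$ times. So the neighbours form at most $2d+1$ slabs.

The $\tilde w$-charge of the collapsed slab is $w(R)$, plus the charges of those of these slabs which belong to the tower of $\alpha$, plus the charge of at most one more $\alpha$-floor. It is therefore at most $(2d+3)D$ in absolute value.

*Step 4: the letters $\gamma\neq\alpha$.* Apply the induction hypothesis to the collapsed path, with charge $\tilde w$ and the given initial data. Set $z_n=0$ whenever $\alpha$ loses.

We claim that the cut values of the other steps are the same in both paths. By linearity, the solution is the sum of a solution with controls $z_n$ and the solution of the step function with charge $w$ which vanishes at the endpoints. The first summand does not see $\alpha$, since $z_n=0$ at its losses and $\tilde w(I_\gamma)=w(I_\gamma)$. For the second, the transfer of charge does not change the step function outside the $\alpha$-floors. This proves the claim. Hence (a) holds, and so do (b)–(d) for steps and letters other than $\alpha$.

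*Step 5: the letter $\alpha$.* If $\alpha$ loses step $n>1$, then $c_n=c_{n-1}-w(P_n)$ by Step 1. If it loses step $1$, then $|c_1|\le2D$. This gives (b).

By Lemma 2.2(2), $F_\alpha-f_\alpha$ is bounded. At each time $n$, the number $F_\alpha$ is one of the following: $0$ (at time $0$), some $f_\gamma(n)$ with $\gamma\ne\alpha$, or $e(n)=f_\gamma(n)-c_n$ with $\gamma\neq\alpha$. So (c) and (d) hold for $f_\alpha$. The argument for $g_\alpha$ is symmetric.

### 3.4. The general case

Cut the path into *blocks*. Each block is the longest stretch, starting at the end of the previous block, in which some letter never wins.

Call a step *special* if it is one of the last two losses of its type suffered by its loser in the block. A block has at most $4d$ special steps. Between special steps, choose $z_n$ by §3.3. At a special step, choose $z_n$ so that the variable $f_\alpha$ or $g_\alpha$ which it updates, computed from time $0$, has absolute value at most $1/2$. This is possible because $c_n$ can be changed by any integer.

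By induction on the blocks, we have
$$|f_\gamma|,\ |g_\gamma|,\ |e|\le \tfrac12$$
at the end of each block. For $e$, this is why the last *two* losses are special. By Lemma 2.2(1), $l$ and $r$ are then bounded independently of the block. Concatenation inside each block gives (b)–(d), and a bound on the load within the block, with uniform constants.

Finally, by maximality of the blocks, a period in which a letter does not win meets at most two blocks. This gives (a), and Proposition 3.1 is proved. ∎

### 3.5. From controls to points

Place finitely many *tokens* in the initial intervals. At each step, every token in the tower of the winner either stays or moves with the piece. These choices assign a final floor to each token.

**Lemma 3.2** (Routing). *Let $o_n\ge0$ be integers with load at most $L$, and let $B\ge0$ be an integer. Place $R=dL+B$ tokens in each initial interval. There are integers $x_n\ge0$ such that, if $o_n+x_n$ tokens move at step $n$, every tower always holds at least $B$ tokens.*

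*Proof.* We keep between $R$ and $R+L$ tokens in every tower other than that of the current winner. The winner then holds between $R-(d-1)L$ and $R$ tokens.

Take $x_n=0$, except at the first step of each run after the first. There the loser is the previous winner, and we choose $x_n$ to bring its number of tokens back to $R$. Until it wins again, it receives at most $L$ more. ∎

**Corollary 3.3.** *In the setting of Proposition 3.1, there is an integer-valued charge $\nu$ with $\nu(I_\gamma)=0$ and $\nu(P_n)=z_n$ for all $\gamma$ and $n$, such that $\sum|\nu|$ is bounded in terms of $d,s,D$.*

*Proof.* Let $q_\gamma(n)$ be the sum of the $z_j$, $j\le n$, over the steps lost by $\gamma$, minus their sum over the steps won by $\gamma$. It differs from $r_\gamma-l_\gamma$ by a bounded amount, so it is bounded at boundary times. By (a), it is bounded at all times for letters other than the current winner. Since $\sum_\gamma q_\gamma=0$, there is a bounded integer $B$ with $|q_\gamma(n)|\le B$ for all $\gamma$ and $n$.

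Route *negative* tokens by Lemma 3.2, with $o_n=\max(-z_n,0)$. Start with the same number of *positive* tokens in each interval, and move $\max(z_n,0)+x_n$ of them at step $n$. This is possible, because the tower of $\gamma$ holds $q_\gamma(n)$ more positive tokens than negative ones. Let $\nu$ count the tokens in each final floor with their signs. ∎

## 4. Discretization of the variation

**Proposition 4.1.** *For all $d$, $V$ and $\delta>0$ there is $M$ with the following property. For every finite path on $d$ letters and every charge $w$ with $\sum|w|\le V$, there is a charge $w'$, supported on at most $M$ floors and with $\sum|w'|\le M$, such that*
$$|w(R)-w'(R)|\le\delta\qquad\text{for every rectangle }R.$$

*Proof.* Treating positive and negative parts separately, it suffices to consider $w\ge0$ and to obtain the error $\delta/2$. Put $\sigma=\delta/16$.

*Step 1: bands and strips.* At each time we divide every tower into *bands* of consecutive floors and into *strips* of consecutive columns. Each band will be a single floor or have charge at most $\sigma$. Each strip will be a single column or have charge at most $\sigma$.

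Bands are defined forwards in time. At time $0$ they are the initial intervals. At each step, cut the bands of the winner along with its tower. Then merge adjacent bands of a tower for as long as their total charge is at most $\sigma$.

Strips are defined backwards in time. At the final time they are the towers. To undo a step, cut the strips of the loser along the boundary of the piece, and return the piece to the winner. Then merge adjacent strips in the same way.

At each time there are at most $2V/\sigma+d$ bands, and at most as many strips. A *cell* is the intersection of a band and a strip of the same tower. There are at most $Q=(2V/\sigma+d)^2$ cells at each time.

*Step 2: a network.* Step $n+1$ divides the towers into $d+1$ *parts*: the towers of the other letters, and the two parts of the winner's tower. Form a directed graph whose vertices at level $n$ are the cells at time $n$.

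Take a part $b$, a band $\rho$ of the time-$n$ tower containing $b$, and a strip $\zeta$ of the time-$(n+1)$ tower containing $b$. Then $\rho\cap b$ lies in one band $\rho'$ at time $n+1$, and $\zeta\cap b$ lies in one strip $\zeta'$ at time $n$. For each such triple, draw an edge from $\rho\cap\zeta'$ to $\rho'\cap\zeta$.

Every final floor defines a directed path from level $0$ to level $N$. Conversely, such a path gives a sequence of parts, and hence a final floor. This floor lies in the bands of the path, by induction forwards from time $0$. It lies in the strips of the path, by induction backwards from time $N$. So paths correspond bijectively to final floors.

*Step 3: rounding.* Let $\eta=\delta/(4Q)$. The charge $w/\eta$ defines a flow on this graph. By the integrality theorem for network flows [FF], there is a non-negative integer flow whose total value, and whose value through each vertex, differ from those of $w/\eta$ by at most $1$. Decompose it into paths and multiply by $\eta$. We obtain a charge $w'\geq0$, supported on at most $V/\eta+1$ floors and of total mass at most $V+\eta$. It differs from $w$ by at most $\eta$ on each cell.

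A rectangle $R$ cuts through at most two bands and two strips, each of $w$-charge at most $\sigma$. Hence $R^-\subset R\subset R^+$, where $R^\pm$ are unions of cells and $w(R^+\setminus R^-)\le4\sigma$. Therefore
$$|w(R)-w'(R)|\le4\sigma+Q\eta=\delta/2.\qquad∎$$

## 5. Proof of Theorem B

Fix a time $N$ and a small $\delta>0$. We construct a step function $\psi_N$ which works up to time $N$, with bounds independent of $N$. Throughout this section, $C$ denotes constants which depend **only on $d$**.

### 5.1. Heavy constituents

Number the runs up to time $N$. Let $\mathcal T_j$ be the tower of the winner of run $j$, at the start of that run. It is a stack of *constituents*:

* the tower of the same letter at the end of the last run which it won, or its initial interval if it has not yet won;
* the pieces which this letter has received since.

Apart from an initial interval, each constituent is a vertical part, of full height, of some $\mathcal T_i$ with $i<j$.

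Give the $k$-th floor of $\mathcal T_j$ the weight $\exp S_k\varphi(x)$, where $x$ is the left endpoint of the base. Call one constituent of largest total weight *heavy*, and the others *light*. If the heavy constituent comes from $\mathcal T_i$, call $i$ the *parent* of $j$. This makes the set of runs into a forest. Among the children of $i$, the *heir* is the one whose subtree contains the latest run.

A floor $k$ of $\mathcal T_j$ lies in a constituent, and so corresponds to a floor of an earlier $\mathcal T_i$, and so on until we reach an initial interval. We call each passage from $\mathcal T_j$ to $\mathcal T_i$ a *link*. A link is *light* if the constituent is light. It is *faithful* if the constituent is heavy and $j$ is the heir of $i$. Let $L(j,k)$ be the number of light links in the history of the floor.

**Lemma 5.1.** *The history of the floor has at most $(d+1)(L(j,k)+1)$ links which are not faithful. Moreover, if $x$ is in the base of $\mathcal T_j$ and $q$ is its height, then*
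$$e^{S_k\varphi(x)}\le(1+e^{-2V})^{-L(j,k)}\sum_{i<q}e^{S_i\varphi(x)}.\tag{5.1}$$

*Proof.* Fix $j_0$. If $i$ is the parent of $j$ and $i<j_0\le j$, then $j$ is the first run from $j_0$ on which is won by its letter. So at most $d$ edges of the forest cross $j_0$ in this sense.

Consider a line of ancestors of $j_0$. Each time it passes from a parent to a child which is not the heir, the heir's subtree contains a run later than $j_0$. This produces an edge crossing $j_0$, and different passages produce different edges. So a sequence of consecutive heavy links has at most $d$ links which are not faithful. The first claim follows.

By (2.1), along the orbit of any $x$ in the base, the heavy constituent weighs at least $e^{-2V}$ times as much as any other. So a light constituent carries at most the fraction $(1+e^{-2V})^{-1}$ of the total weight. Multiplying along the history gives (5.1). ∎

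**Lemma 5.2** (Tracking points). *There is a set $Y$ of $d(d+1)$ points, defining a refinement of $T_0$, and there are points $y_j\in Y\cap\mathcal T_j$, with the following property. If $j$ is the heir of $i$, then $y_j=y_i$, and this point lies in the heavy constituent of $\mathcal T_j$.*

*Proof.* Put $o_n=1$ if $P_n$ is the heavy constituent of an heir, and $o_n=0$ otherwise. The load is at most $1$. Apply Lemma 3.2 with $L=B=1$.

At the start of each run $j$ we designate one token in $\mathcal T_j$. It is the token of the parent if $j$ is an heir, and any token otherwise. If the heavy constituent of the heir of $j$ is a piece, the designated token moves with that piece. Otherwise it stays throughout run $j$. This is possible because the winner always keeps at least one token. A token which is not in the winner's tower does not move, so the heir finds it in its heavy constituent.

For each token choose a point in its final floor. We can choose these points on distinct orbits which contain no endpoint. ∎

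### 5.2. The step function

Consider the finite path of the refinement $T_0'$ defined by $Y$, up to time $\tau(N)$. It has $d(d+2)$ letters. From now on, final floors and charges refer to this path.

Take as boundary times the endpoints of its runs, together with the times $\tau(n)$, where $n\le N$ is a Zorich time of $T_0$. By Lemma 2.1 there are at most two stages in each run.

For a final floor $x=[a,b)$, put $w_\varphi(x)=\varphi(b)-\varphi(a)$, or $w_\varphi(x)=0$ if $x$ ends an initial interval of $T_0'$. Proposition 4.1 gives a charge $w'$ such that $w=w'-w_\varphi$ is at most $\delta$ in absolute value on every rectangle.

Apply Proposition 3.1 and Corollary 3.3 to the charge $w/\delta$, with $s=2$, $D=1$, $l_\gamma(0)=0$ and $r_\gamma(0)=w(I_\gamma)/\delta$. We obtain an integer charge $\nu$ with $\sum|\nu|\le C$.

Let $\psi_N$ be the step function with charge $w'+\delta\nu$ which agrees with $\varphi$ at the endpoints of $T_0'$. Its number of steps and its sup norm are bounded independently of $N$, the former in terms of $d,V,\delta$ only.

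At the left endpoints of final floors, $\psi_N-\varphi$ agrees with the step function $\Delta$ which has charge $w+\delta\nu$ and vanishes at the endpoints of $T_0'$. The solution of $\Delta$ is $\delta$ times the solution given by Proposition 3.1. The letters of $T_0$ and the points of $Y$ are letters of $T_0'$. So (2.3) gives, for every endpoint $u_\gamma$ of $T_0$ and every $n\le N$,
$$S_{a_\gamma(n)}\Delta(u_\gamma)\le C\delta,\qquad S_{-b_\gamma(n)}\Delta(u_\gamma)\le C\delta.\tag{5.2}$$
At Zorich times these two sums are at most $C\delta$ in absolute value, and so are the corresponding sums for the points of $Y$.

### 5.3. The error inside the towers

In this paragraph, $x$ and $x'$ are left endpoints of final floors in the base of a tower of $T_0$ of height $q$, at a time $n\le N$.

Such a tower is a union of at most $d(d+2)$ towers of $T_0'$. The charge of $\Delta$ is at most $C\delta$ on each rectangle, and $\Delta$ has an additional jump of size at most $\delta$ at each point of $Y$. Therefore
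$$|S_k\Delta(x)-S_k\Delta(x')|\le C\delta\qquad(0\le k\le q).\tag{5.3}$$
Together with the two-sided bounds above, this gives, at Zorich times,
$$|S_k\Delta(x)|\le C\delta\quad\text{if $k=q$, or if floor $k$ contains $u_\gamma$ or a point of $Y$.}\tag{5.4}$$

Suppose that the tower is $\mathcal T_j$, with letter $\gamma$. The first floor of each constituent has left endpoint $T_0^{a_\gamma(m)}u_\gamma$ or $T_0^{-b_\gamma(m)}u_\gamma$ for some $m\le n$. So (5.2), (5.3) and (5.4) give
$$S_k\Delta(x)\le C\delta\quad\text{if $k$ is the first floor of a constituent.}\tag{5.5}$$

**Lemma 5.3.** *For every floor $k$ of $\mathcal T_j$ we have $S_k\Delta(x)\le C\delta\,(1+L(j,k))$.*

*Proof.* Let $k_j$ be the floor of $\mathcal T_j$ containing $y_j$, and put
$$A(j,k)=S_{k-k_j}\Delta(y_j).$$
By (5.3) and (5.4), $A(j,k)$ differs from $S_k\Delta(x)$ by at most $C\delta$.

Suppose that floor $k$ lies in a constituent which comes from $\mathcal T_i$ and starts at floor $k_0$. If the link is faithful, then $A(j,k)=A(i,k-k_0)$, since by Lemma 5.2 both are the sum over the same orbit segment of $y_j=y_i$. For any link, (5.5) gives
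$$S_k\Delta(x)=S_{k_0}\Delta(x)+S_{k-k_0}\Delta(T_0^{k_0}x)\le A(i,k-k_0)+C\delta.$$
So $A(j,k)\le A(i,k-k_0)+C\delta$. If the constituent is an initial interval, then $A(j,k)\le C\delta$ by (5.5).

Thus only links which are not faithful contribute, and Lemma 5.1 concludes the proof. ∎

### 5.4. Conclusion

Let $u=u_\gamma$ and suppose that $Z=\sum_{k\ge0}\exp S_k\varphi(u)<\infty$. Each point $T_0^ku$ with $1\le k<a_\gamma(N)$ lies on the left side of a piece, in some floor $k'$ of a tower $\mathcal T_j$. By (5.1),
$$L(j,k')\le\frac{\log Z-S_k\varphi(u)}{\log(1+e^{-2V})}.$$
By (5.2), the sum of $\Delta$ from $u$ to the base of this piece is at most $C\delta$. Adding the estimate of Lemma 5.3, we get
$$S_k\psi_N(u)-S_k\varphi(u)\le C\delta\left(1+\frac{\log Z-S_k\varphi(u)}{\log(1+e^{-2V})}\right).$$
The same argument applies to $-b_\gamma(N)\le k<0$ when the backward series converges, using the second inequality of (5.2).

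Since $C$ depends only on $d$, we can choose $\delta=\delta(d,V,\varepsilon)$ with $C\delta\le\varepsilon\log(1+e^{-2V})$. Then, in these ranges of $k$,
$$S_k\psi_N(u)\le(1-\varepsilon)S_k\varphi(u)+\varepsilon(1+\log Z).\tag{5.6}$$

The functions $\psi_N$ are uniformly bounded and have a bounded number of steps. So a subsequence converges pointwise to a function $\psi$ which is constant on each of boundedly many open intervals covering all but finitely many points. Changing its values at these points to make it right-continuous alters the sums along an orbit by a bounded amount.

Letting $N\to\infty$ in (5.6) gives part (2) of Theorem B whenever $a_\gamma(N)$, respectively $b_\gamma(N)$, tends to infinity. The two exceptional half-orbits, which pass through $0$, agree after one iterate with half-orbits already treated.

For part (1), let $n$ be a Zorich time. Take $x\in I^{(n)}$ whose orbit avoids the discontinuities of $\varphi$ and the finitely many exceptional points of $\psi$. The left endpoint of the final floor containing $x$ tends to $x$ as $N\to\infty$, and $\psi_N$ is constant on final floors. So (5.4) with $k=q$ gives $|\psi^{(n)}(x)-\varphi^{(n)}(x)|\le C\delta\le\varepsilon$. ∎

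## 6. Proof of Theorem A

Let $T$ be an irrational GIET of class P on $d$ intervals, and let $T_0$ and $h$ be as in §2.1. If $h$ is injective, then $T$ is conjugate to $T_0$ and we are done. Assume that it is not.

### 6.1. Gaps and their labels

Let $X=([0,1)\times\{+\})\cup((0,1]\times\{-\})$, with the lexicographic order in which $-<+$. The map $T_0$ acts bijectively on $X$, and functions of bounded variation extend to $X$, by taking one-sided limits.

Call $y\in[0,1]$ *singular* if $y=1$ or $y$ lies on the orbit of an endpoint of $T_0$, and *regular* otherwise. We define the *gaps* of $T$ and their labels as follows.

* If $y$ is regular, the interior of $h^{-1}(y)$, when non-empty, is a gap with label $(y,+)$.
* If $y$ is singular, then $h^{-1}(y)$ contains exactly one point which is $1$ or lies on the orbit of an endpoint of $T$, because $T_0$ has no connections. This point cuts the interior of $h^{-1}(y)$ into two open intervals. Those which are non-empty are gaps, with labels $(y,-)$ and $(y,+)$.

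Let $\Lambda\subset X$ be the set of labels, and let $W_\xi$ be the gap with label $\xi$. The labelling preserves order, and $T$ maps $W_\xi$ homeomorphically onto $W_{T_0\xi}$.

The gaps are dense in $[0,1]$. Indeed, an open interval either lies in a fibre of $h$ or, by minimality of $T_0$, contains a non-degenerate fibre.

Let $V$ be the variation of $\log DT$. Define $\varphi(y)$ to be the right limit of $\log DT$ at $\max h^{-1}(y)$. This function is right-continuous and has variation at most $V$. The gaps along one orbit lie in distinct fibres. Summing the oscillations of $\log DT$ around these fibres, we get
$$\left|\log\frac{|W_{T_0^k\xi}|}{|W_\xi|}-S_k\varphi(\xi)\right|\le V\qquad(\xi\in\Lambda,\ k\in\mathbb Z).$$
Since gaps are disjoint,
$$\sum_{k\in\mathbb Z}\exp S_k\varphi(\xi)<\infty\qquad(\xi\in\Lambda).\tag{6.1}$$

**Lemma 6.1.** *At most $d$ regular orbits carry gaps.*

*Proof.* Otherwise there are two regular points $y,y'$, on distinct orbits and carrying gaps, which lie in the same tower at infinitely many times. We may assume that $y'$ is $k_n\ge0$ floors above $y$ at these times.

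The floors shrink to points and $y'$ is not on the orbit of $y$, so $k_n\to\infty$. Comparing the two orbit segments floor by floor, as in (2.1), gives
$$|S_{k_n}\varphi(y)+S_{-k_n}\varphi(y')|\le V.$$
But both terms tend to $-\infty$, by (6.1). ∎

### 6.2. Summability for a step function

Refine $T_0$ by marking one point on each regular orbit carrying a gap. The refinement has at most $2d$ intervals and no connections. The set $\Lambda$ is now a finite union of orbits of points lying over endpoints or over $1$. Apply Theorem B to the refinement and to $\varphi$, with $\varepsilon=1/2$, to obtain a step function $\psi$.

Let $\xi\in\Lambda$. Since there are no connections, its forward half-orbit eventually follows the forward orbit of some endpoint, on a fixed side. The same holds for its backward half-orbit. Changing side alters the Birkhoff sums of $\varphi$ and $\psi$ by at most their variations. So (6.1) and Theorem B(2) give
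$$\sum_{k\in\mathbb Z}\exp\big(2S_k\psi(\xi)\big)<\infty\qquad(\xi\in\Lambda).$$
Hence there are positive masses $(m_\xi)_{\xi\in\Lambda}$, of total mass $1$, such that
$$m_{T_0\xi}=e^{2\psi(\xi)}m_\xi.$$

### 6.3. The affine model and the conjugacy

Define
$$J_\xi=\Big(\sum_{\xi'<\xi}m_{\xi'},\ \sum_{\xi'\le\xi}m_{\xi'}\Big),\qquad p(y)=\sum_{\xi<(y,+)}m_\xi,\qquad p(1)=1.$$
The function $p$ is strictly increasing, by minimality of $T_0$.

Partition $[0,1)$ into finitely many intervals $[a,b)$ on which $T_0$ is a translation and $\psi$ is constant. Let $A$ map $[p(a),p(b))$ affinely and increasingly onto $[p(T_0a),\,p(T_0a+b-a))$. On the labels lying over $[a,b)$, from $(a,+)$ to $(b,-)$, the map $T_0$ preserves the order and multiplies all masses by $e^{2\psi(a)}$. So $A$ is an affine interval exchange, with slope $e^{2\psi(a)}$ on this interval, and $A(J_\xi)=J_{T_0\xi}$.

Choose an increasing homeomorphism $H:W_\xi\to J_\xi$ for one label in each orbit. Extend it to all gaps by the rule $H\circ T=A\circ H$. Then $H$ is an increasing bijection between two dense open subsets of $[0,1]$. It therefore extends to an increasing homeomorphism of $[0,1]$.

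The identity $H\circ T=A\circ H$ holds on a dense set, and both sides are right-continuous, so it holds everywhere. Thus $T$ is conjugate to $A$. The map $A$ is continuous and piecewise affine on each interval $H(I_\gamma)$. By Theorem B and Lemma 6.1, its number of affine pieces is bounded in terms of $d$ and $V$. This proves Theorem A. ∎

The Corollary follows, since piecewise affine maps are of class P, and conjugacy preserves both wandering intervals and the semi-conjugacy to $T_0$.
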